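\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
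\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\mathbf P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\der}{(\log q)^{-r}\Big(\frac{d}{ds}\Big)^r\Big|_{s=0}}

\title[A Gross--Kohnen--Zagier type formula in rank $2n$]{A Gross--Kohnen--Zagier type formula for shtukas of rank $2n$ with parahoric level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two \'etale double covers of a curve over a finite field define two cycles of middle dimension on the moduli stack of $PGL_{2n}$-shtukas with $r$ legs and parahoric level. We show, for every $n$, that the intersection number of their $\pi$-parts is the $r$-th derivative of the product of a linear period and a twisted linear period of $\pi$. The case $n=1$ contains the formulas of Howard--Shnidman (in odd characteristic) and H.~Li. For $n>1$ we use an auxiliary level structure of elliptic type, which makes the intersection proper, and the $\pi$-parts are taken in the numerical sense.
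\end{abstract}
\maketitle

\section{Introduction}

Yun and Zhang \cite{YZ1,YZ2} expressed higher central derivatives of $L$-functions for $PGL_2$ as self-intersection numbers of Heegner--Drinfeld cycles. Howard and Shnidman \cite{HS} intersected the cycles of two different double covers and obtained an analogue of the Gross--Kohnen--Zagier formula \cite{GKZ}. H.~Li \cite{Li} extended their result to Iwahori level. Howard and Shnidman suggested that their period relations should persist for the linear periods of $GL_{2n}$, and Howard and Q.~Li \cite[\S1.4]{HL} sketched the intersection formula to be expected. In this paper we prove such a formula for every $n$ and for derivatives of arbitrary order.

Let $k=\mathbb F_q$ with $q$ odd. Let $X$ be a smooth projective geometrically connected curve over $k$, with genus $g$, function field $F$ and ad\`ele ring $\mathbb A$. Let $\nu_i:Y_i\to X$, $i=1,2$, be \'etale double covers and $Y=Y_1\times_XY_2$. Let $Y_3$ be the quotient of $Y$ by the diagonal involution, and $Y_0=X\sqcup X$. If $\chi_1$ is the quadratic character of $Y_1/X$, then $\eta=\chi_1\circ\mathrm{Nm}_{Y_3/X}$ is that of $Y/Y_3$. As in \cite{Li}, the level is a set of places $\Sigma=\Sigma_f\sqcup\Sigma_\infty$ of total degree $N$, with $\Sigma_f$ split and $\Sigma_\infty$ inert in both $Y_1$ and $Y_2$. Put
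\[
G=PGL_{2n},\qquad H_i=(\mathrm{Res}_{Y_i/X}GL_n)/\mathbb G_m\quad(0\le i\le 3).
\]
At $\Sigma$ we use the parahoric subgroup of type $(n,n)$, which is the Iwahori subgroup when $n=1$.

We also allow arbitrary level at a finite set $S$ of places that split in $Y$, disjoint from $\Sigma$. Choose a point of $Y$ over each place of $S$. This identifies every $H_i(F_S)$ with the block diagonal subgroup defined by $\theta=\mathrm{diag}(1_n,-1_n)$. Take $g_1,g_2\in GL_{2n}(F_S)$ and a compact open subgroup $K_S\subset GL_{2n}(F_S)$ containing the scalars $\cO_S^\times$. We call this datum \emph{admissible} if the following hold for all $\gamma\in g_2K_Sg_1^{-1}$, written in $n\times n$ blocks $\gamma_{ij}$.
\begin{enumerate}
\item The blocks are invertible. The characteristic polynomial of $\gamma_{11}^{-1}\gamma_{12}\gamma_{22}^{-1}\gamma_{21}$ is separable at every place of $S$, and irreducible at one of them.
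\item $|\det\gamma_{11}\gamma_{21}|_S/|\det\gamma_{12}\gamma_{22}|_S=q^{e}$, with $e$ independent of $\gamma$.
\end{enumerate}
If $g_2g_1^{-1}$ satisfies (1), every sufficiently small $K_S$ is admissible. When $n=1$ and $Y_1\not\cong Y_2$ we also call $S=\varnothing$ admissible, with $e=0$.

Let $K\subset G(\mathbb A)$ be the resulting level, hyperspecial outside $\Sigma\cup S$. Let $\mu\in\{\pm1\}^r$ satisfy the usual degree condition \eqref{degree}. There is a smooth stack $\Sht^\mu_G$ of dimension $2nr$ over $(X-S)^r$. Shtukas of rank $n$ on $Y_i$, translated by $g_i$, give a Heegner--Drinfeld cycle $Z_i^\mu$ of dimension $nr$. For a cuspidal automorphic representation $\pi$ of $G(\mathbb A)$ we define $(Z^\mu_{1,\pi},Z^\mu_{2,\pi})$ by intersecting $Z_1^\mu$ with the image of $Z_2^\mu$ under a Hecke projector onto $\pi$ (Definition \ref{pipart}). The analytic side involves the periods
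\[
\mathscr P_0(\phi,s)=\int_{[H_0]}\phi(hg_1)\Big|\frac{\det h^+}{\det h^-}\Big|^{2s}dh,\qquad
\mathscr P_3(\phi)=\int_{[H_3]}\phi(hg_2)\,\eta(\det h)\,dh,
\]
whose normalizations are given in Section \ref{periods}.

\begin{theorem}\label{main}
Let $n\ge1$ and fix an admissible datum. The intersection of $Z_1^\mu$ with every Hecke translate of $Z^\mu_2$ is proper. For every cuspidal $\pi$ one has
\[
(Z^\mu_{1,\pi},Z^\mu_{2,\pi})=\der\Big(q^{-(nN+e)s}\sum_\phi\frac{\mathscr P_0(\phi,s)\mathscr P_3(\overline\phi)}{\langle\phi,\phi\rangle}\Big),
\]
where $\phi$ runs through an orthogonal basis of $\pi^K$.
\end{theorem}

For $n=1$ and $S=\varnothing$ this is \cite[Theorem 1.1]{Li}, up to conventions for the sign of $s$ and of the second period. For $r=0$ it is a relation among the periods over the four groups $H_i$, a higher rank form of \cite[Theorem D]{HS}. When $S\ne\varnothing$ the two covers may be isomorphic.

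One Steinberg place with Iwahori level already gives an admissible datum, and it changes the periods only by an explicit factor. Let $S=\{v\}$. Let $K_v$ be the stabilizer of a complete lattice chain $\Lambda_0=\cO_v^{2n}\supset\Lambda_1\supset\cdots$ which is $\theta$-stable, with $\theta=(-1)^j$ on $\Lambda_j/\Lambda_{j+1}$. Let $g_1$ fix the even lattices and move each odd one to a lattice that is not $\theta$-stable. Put $g_2=g_1\Pi$, where $\Pi\Lambda_j=\Lambda_{j+1}$. Write $\mathscr P_i^\circ$ for the standard periods, formed with $1$ in place of $g_1$ and $g_2$, and set
\[
C_\pi(s)=q^{-nNs}\sum_\phi\frac{\mathscr P^\circ_0(\phi,s)\mathscr P^\circ_3(\overline\phi)}{\langle\phi,\phi\rangle}.
\]

\begin{theorem}\label{steinberg}
If $\operatorname{char}k\nmid n$, this datum is admissible. If moreover $\pi_v$ is the twist of the Steinberg representation by the unramified character of order two, then
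\[
(Z^\mu_{1,\pi},Z^\mu_{2,\pi})=2\,\der\big((1+q_v^{-2s})\,C_\pi(s)\big).
\]
In particular the pairing is zero if $r<\operatorname{ord}_{s=0}C_\pi$, and nonzero if $r=\operatorname{ord}_{s=0}C_\pi$.
\end{theorem}

The period $\mathscr P_0^\circ(\phi,s)$ is the integral by which Friedberg and Jacquet \cite{FJ} represent $L(\pi,\frac12+2s)$. Both theorems come from a term by term comparison. The intersection decomposes according to an invariant, which is a monic polynomial $P\in F[T]$ of degree $n$ (Section \ref{invariants}).

\begin{theorem}\label{terms}
Suppose that the datum is admissible, or that $S=\varnothing$ and $n$ is arbitrary. For every Hecke operator and every regular irreducible $P$, the part of the intersection with invariant $P$ is proper. Its degree is $(\log q)^{-r}$ times the $r$-th derivative at $s=0$ of the orbital integral \eqref{Jglobal}.
\end{theorem}

We follow the relative trace formula method of \cite{YZ1,HS,Li}. Section 2 defines the cycles. Section 3 studies the Hitchin type fibration. In \cite{HS,Li} this map is finite. For $n>1$ its fibers have positive and varying dimension, and the spectral curves may have vertical components. We prove a support theorem for it by combining Ng\^o's argument \cite{Ngo} with dimension estimates from affine quivers and punctual Hilbert schemes. Section 4 factors the intersection numbers into local ones, Section 5 treats the analytic side, and Section 6 compares the two sides.

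The local identity that we need is a form, with many legs, of the fundamental lemma of Guo and Jacquet \cite{Guo} and of the linear arithmetic fundamental lemma; see \cite{HL,LM,HM,QL} for these conjectures and for earlier cases. Wang and Zhang \cite{WZ} suggested that Hitchin fibrations might prove the former. In other directions, Bieker \cite{Bi} has extended the formula of Yun and Zhang to deeper level, and Liu and Wang \cite{LW,Wa} have treated Rankin--Selberg cycles in higher rank.

For $n>1$ our result falls short of the statement one would like in two respects. We do not treat reducible or singular invariants, so Theorem \ref{main} needs $S\neq\varnothing$. Also, the cycles are not proper, and we do not identify the pairing with a cup product of cohomology classes.

\section{The shtuka side}

In Sections 2--4 the two \'etale double covers are arbitrary and may be disconnected. In Section 5 we apply the same constructions to $(Y_0,Y_3)$. Moduli stacks are taken over $\bar k$.

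\subsection{Bundles with parahoric level structure}
Let $\tau$ denote the Frobenius of the test scheme. An \emph{orientation} is a choice of a point $o(\bar x)=(o_1(\bar x),o_2(\bar x))\in Y(\bar k)$ above each $\bar x\in\Sigma(\bar k)$, such that the image of $o$ in $Y_3$ is $\tau$-stable. It exists because $\Sigma$ splits in $Y_3$. At each $\bar x$, the pull-back ${}^\tau o$ either equals $o$ or is conjugate to it in both coordinates. Fix $o$, and fix a divisor $D_\infty$ on $\Sigma(\bar k)$ with coefficients in $\frac12\mathbb Z$ which is non-integral exactly where ${}^\tau o\ne o$. The auxiliary data of \cite{YZ2,Li} give such a choice, with one such point over each place of $\Sigma_\infty$.

Let $\Bun$ classify bundles $\cV$ of rank $2n$ on $X$ with subsheaves $\cV(-\bar x)\subset\cV(-\frac12\bar x)\subset\cV$ of colength $n$ in $\cV$, for $\bar x\in\Sigma(\bar k)$. Such a bundle can be twisted by any half-integral divisor on $\Sigma(\bar k)$. Let $\Bun_i$ classify bundles $\cE$ of rank $n$ on $Y_i$. It maps to $\Bun$ by
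\[
\cV=\nu_{i*}\cE,\qquad \cV(-\tfrac12\bar x)=\nu_{i*}\cE(-o_i(\bar x)).
\]
These stacks are smooth, of dimensions $4n^2(g-1)+n^2N$ and $2n^2(g-1)$. Put $\Fr(\cV)={}^\tau\cV(D_\infty)$. A half twist exchanges the two orientations at a point, so $\Fr$ lifts to $\Bun_i$.

Let $\Mod_d$ classify injections $\varphi:\cV\to\cV'$ of colength $d$ which are isomorphisms, respecting the level structures, near $\Sigma\cup S$. It is smooth of relative dimension $2nd$ over $\Bun$.

\subsection{The Hecke stacks}
Let $\Hk^+$ classify a leg $x\in X$ and an inclusion of two objects of $\Bun$, all of whose half twists have as cokernel a line bundle on the graph of $x$. Let $\Hk^-$ be its transpose. Over $\Bun\times X$ it is a $\mathbb P^{2n-1}$-bundle, blown up along a $\mathbb P^{n-1}$-subbundle over $\Sigma$. Both projections to $\Bun$ are therefore smooth and projective of relative dimension $2n$. The analogous stacks $\Hk_i^\pm$ for $\Bun_i$, with a leg on $Y_i$, have relative dimension $n$.

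Let $\Hk^+_{(d)}$ classify commutative squares whose columns lie in $\Mod_d$ and whose rows lie in $\Hk^+$ and have the same leg. For a leg near $\Sigma$ it is pulled back from $\Hk^+$. Elsewhere it is cut out in a product of two $\mathbb P^{2n-1}$-bundles over $\Mod_d\times X$ by the $2n-1$ equations $\varphi(l)\subset l'$. Where $\varphi(l)\neq0$ it is smooth of dimension $\dim\Mod_d+2n$. The condition $\varphi(l)=0$ says that $\varphi$ factors into maps of colengths $1$ and $d-1$, so this locus has dimension $\dim\Mod_d+2n-1$. Hence $\Hk^+_{(d)}$ and its transpose $\Hk^-_{(d)}$ are local complete intersections of pure dimension $\dim\Mod_d+2n$.

\subsection{Shtukas and the Heegner--Drinfeld cycles}
For a word $\mu\in\{\pm1\}^r$, let $\Hk^\mu$ be the derived fiber product of $\Hk^{\mu_1},\dots,\Hk^{\mu_r}$, with end maps $p_0,p_r$. The stack of shtukas is the derived locus $p_r\cong\Fr\circ p_0$. It is empty unless
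\begin{equation}\label{degree}
\textstyle\sum_i\mu_i=2n\deg D_\infty .
\end{equation}
Make the same construction with $\Hk_i$ and $\Hk_{(d)}$. All three are separated Deligne--Mumford stacks. Since $\Fr$ has zero differential, the tangent complex of each is the relative tangent complex of $p_r$. So the first two are smooth of dimensions $2nr$ and $nr$, and the third is quasi-smooth of virtual dimension $2nr$. On the third, the divisor $D$ of $\det\varphi$ is locally constant and defined over $k$.

Now restrict the legs to $X-S$, work up to isogeny at $S$, add a $K_S$-orbit of bases of the rational Tate module at $S$, and divide by the groupoid $\Pic_X(k)$. The first stack becomes $\Sht_G^\mu$. The third becomes a disjoint union of Hecke correspondences $\Sht^\mu(h_D)$. For the second, we require that the involution $(1,-1)\in\cO_{Y_i}\otimes F_S$ be $K_S$-conjugate to $g_i^{-1}\theta g_i$ in the given basis. The result is the \emph{Heegner--Drinfeld cycle} $Z^\mu_i\to\Sht^\mu_G$.

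Let $\bD=(D_1,\dots,D_m)$, $m\ge1$, be effective divisors on $X-\Sigma-S$. Form the derived fiber product over $\Sht_G^\mu$
\[
\cZ(\bD)=Z_1^\mu\times\Sht^\mu(h_{D_1})\times\cdots\times\Sht^\mu(h_{D_m})\times Z_2^\mu .
\]
It is quasi-smooth of virtual dimension zero. In $K$-theory its virtual tangent bundle is a sum over the legs. Each leg contributes the following combination of relative tangent complexes:
\begin{equation}\label{tangent}
T_{\Hk_1}+T_{\Hk_2}+\sum_{j=1}^mT_{\Hk_{(\deg D_j)}}-\sum_{j=0}^mT_{\Hk}.
\end{equation}
This class depends only on a finite infinitesimal neighborhood of the leg. When $\cZ(\bD)$ is proper, the degree of its virtual class is the intersection number
\[
\mathbb I^\mu(\bD)=\langle Z_1^\mu,\ h_{D_1}*\cdots*h_{D_m}*Z^\mu_2\rangle .
\]

On automorphic forms, $(h_D\phi)(\cV)$ is the sum of $\phi(\cV')$ over all $\cV'\supset\cV$ with determinant divisor $D$. The products $h_\bD=h_{D_1}\cdots h_{D_m}$ span the spherical Hecke algebra $\mathscr H$ of $G$ away from $\Sigma\cup S$.

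\begin{definition}\label{pipart}
Choose $\sum c_\bD h_\bD\in\mathscr H$ acting on $L^2(G(F)\backslash G(\mathbb A)/K)$ as the orthogonal projector onto $\pi^K$, and put $(Z^\mu_{1,\pi},Z^\mu_{2,\pi})=\sum c_\bD\,\mathbb I^\mu(\bD)$.
\end{definition}

Such a projector exists by Lemma \ref{projector}, and independence of the choice is part of Theorem \ref{main}. This is the numerical definition used in \cite{HS}. For $n=1$ and $S=\varnothing$ it agrees with the cohomological definition of \cite{Li}. Indeed, the virtual class of $\Sht^\mu(h_D)$ is then its fundamental class \cite[\S4.2]{Li}, and the projector can be chosen to act as the projector on cohomology as well \cite[\S6.3]{Li}.

\section{The Hitchin type fibration}

In this section $S=\varnothing$. Fix $d_1,\dots,d_m\ge0$ with sum $d$.

\subsection{The moduli space and its base}\label{invariants}
Consider the fiber product $\Bun_1\times\Mod_{d_1}\times\dots\times\Mod_{d_m}\times\Bun_2$ over $\Bun$. It classifies chains
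\[
\nu_{1*}\cE_1=\cV_0\subset\cV_1\subset\dots\subset\cV_m=\nu_{2*}\cE_2 .
\]
Let $D_j$ be the divisor of the $j$-th step, $D=\sum D_j$, and $\varphi:\cV_0\to\cV_m$ the composite. Let $\theta_i$ be a local generator of the anti-invariant part of $\nu_{i*}\cO_{Y_i}$, with $\theta_3=\theta_1\otimes\theta_2$. Both $\theta_1$ and $\theta_2$ act on the generic fiber $V$. Following \cite[\S2]{HL}, put
\[
w=\tfrac12(\theta_1\theta_2+\theta_2\theta_1),\qquad z=\tfrac12(\theta_1\theta_2-\theta_2\theta_1).
\]
Then $w$ commutes with $\theta_1$ and $\theta_2$, $z$ anticommutes with them, and $z^2=w^2-\theta_3^2$. The \emph{invariant} $P(T)$ is the characteristic polynomial of $w$ on $\cE_1$. It descends to $X$, and $P^2$ is the characteristic polynomial of $w$ on $V$ \cite[\S2.2]{HL}.

\'Etale locally we normalize $\theta_i^2=1$ and write $\varphi$ in blocks $\varphi_{ij}$ for the eigenspaces of $\theta_1$ on $\cV_0$ and of $\theta_2$ on $\cV_m$. Since $2w=\theta_1\theta_2+(\theta_1\theta_2)^{-1}$, we have
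\begin{equation}\label{pencil}
\det(\theta_2\varphi-\lambda\varphi\theta_1)=\pm(2\lambda)^n\,\bP\Big(\frac{\lambda+\lambda^{-1}}2\Big),\qquad \bP:=\det\varphi\cdot P .
\end{equation}
Thus $\bP$ has integral coefficients. Taking $\lambda=\pm1$ gives, up to units,
\begin{equation}\label{blocks}
\bP(1)=\det\varphi_{12}\det\varphi_{21},\qquad \bP(-1)=\det\varphi_{11}\det\varphi_{22}.
\end{equation}
When the blocks are invertible, a direct computation gives
\begin{equation}\label{cross}
\varphi_{11}^{-1}\varphi_{12}\varphi_{22}^{-1}\varphi_{21}=(w-1)(w+1)^{-1}.
\end{equation}
Throughout, $t$ denotes a local uniformizer on $X$. At $\bar x\in\Sigma(\bar k)$ choose the signs so that $\theta_i=1$ at $o_i(\bar x)$. Both $\theta_i$ then act by $1$ on $\cV_0/\cV_0(-\frac12\bar x)$ and by $-1$ on $\cV_0(-\frac12\bar x)/\cV_0(-\bar x)$. So $t$ divides $\varphi_{12}$ and $(\theta_1-\theta_2)^2=2-2w$. Hence $w'=(w-1)/t$ is integral at $\bar x$.

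Let $\mathbb S$ be the ruled surface over $X$ with fiber coordinate $T$ away from $\Sigma$ and $(T-1)/t$ at $\Sigma$. It is defined over $k$. Let $R\subset\mathbb S$ be the closure of $\{T^2=\theta_3^2\}$, and $R_\infty$ the section at infinity. The \emph{spectral curve} $C\subset\mathbb S$ is given by $\bP$ away from $\Sigma$ and by the characteristic polynomial of $w'$ at $\Sigma$.

The base $A$ is the $k$-variety of tuples $a=(D_1,\dots,D_m,P)$, with $D$ disjoint from $\Sigma$, that satisfy these integrality conditions. Let $p$ be the arithmetic genus of $C$. We have
\begin{equation}\label{numerics}
C^2=2nd-n^2N,\qquad p=1+n(g-1)+(n-1)d-\tbinom n2N .
\end{equation}
For large $d$, Riemann--Roch shows that $A$ is an affine bundle over a product of symmetric powers of $X-\Sigma$, and that
\[
\dim A=d+\sum_{j=1}^n(d-jN+1-g)=C^2+1-p .
\]

We call $P$ \emph{regular} if it is separable and prime to $T^2-\theta_3^2$. Then $\theta_1,\theta_2$ generate a quaternion algebra $B=L\langle\theta_1,z\rangle$ over $L=F[T]/(P)$, and $V$ is a $B$-module of rank two over $L$. After extending the constants to an algebraically closed field, $B$ splits. This module is then unique, and its endomorphisms are the scalars.

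On $Y$ the block $\varphi_{11}$ is a globally defined map between the pull-backs of $\cE_1$ and $\cE_2$, and the four blocks are its conjugates. For regular $P$ let $E$ be the divisor of $\det\varphi_{11}$ on $Y$, with the forced zeros of order $n$ of $\det\varphi_{12}$ over $\Sigma$ removed. By \eqref{blocks}, $E$ and $C\cap R$ have the same push-forward to $X$. So $E$ takes finitely many values for given $a$.

Write $C=C_0+C_{\rm vert}$, where the vertical part consists of $\rho'$ distinct fibers with total multiplicity $\rho$. Let $\delta$ be the $\delta$-invariant of $C_0$. Define $A^\heartsuit\subset A$ by the conditions that $P$ is regular, that $P$ is irreducible on every geometric component of $Y$, and that
\[
\delta+n\rho\le d/4 .
\]
The geometric genus of $C_0$ is $\tilde p=p-(n-1)\rho-\delta$. Both $p-\tilde p$ and $\rho$ are upper semicontinuous, so $A^\heartsuit$ is open.

Fix a line bundle $\cN$ of degree one on $X$. Take the chains lying over $A^\heartsuit$, remove their scalar automorphisms by rigidification, and divide by $\cN^{\mathbb Z}$. We obtain an algebraic space and a morphism
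\[
f:M\longrightarrow A^\heartsuit .
\]
A power of $\Fr$ is the usual Frobenius of $M$ over a finite extension of $k$, so $\Fr$ defines a $k$-structure on $M$.

We also use the spectral curve $C'$ of the twisted endomorphism $\det\varphi\cdot w$. It is finite flat over $X$ and birational to $C_0$. All the $\cV_j$ are $\cO_{C'}$-modules. Hence $\Pic(C')$ acts on $M$ over $A^\heartsuit$, and this action preserves $E$.

\subsection{The spectral description}
\begin{lemma}\label{spectral}
Let $P$ be regular, and let $\bar x$ be a geometric point over which $C$ has no vertical component. The completed chain $\Lambda_0\subset\dots\subset\Lambda_m$ at $\bar x$ is a direct sum over the points $y\in C$ above $\bar x$. To give the summand at $y$ is to give a rank one $\widehat\cO_{C,y}$-lattice $\Lambda$, together with
\begin{enumerate}
\item a submodule of $\Lambda/\xi\Lambda$, if $y\in R$;
\item a flag in $\Lambda/\xi\Lambda$ whose steps have the lengths prescribed by $D_1,\dots,D_m$, if $y\in R_\infty$.
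\end{enumerate}
Here $\xi$ is a local equation of $R$ or $R_\infty$.
\end{lemma}

\begin{proof}
Suppose $\bar x\notin\Sigma$. Choose a constant $c_0=(\lambda+\lambda^{-1})/2$ with $\bP(c_0)$ a unit. By \eqref{pencil}, $\theta_2-\lambda^{\pm1}\theta_1$ maps $\Lambda_0$ onto $\Lambda_m$. So $(\theta_1\theta_2-\lambda^{\pm1})^{-1}$ preserves $\Lambda_0$. Then
\[
(w-c_0)^{-1}=2\theta_1\theta_2(\theta_1\theta_2-\lambda)^{-1}(\theta_1\theta_2-\lambda^{-1})^{-1}
\]
preserves $\Lambda_0$ and $\Lambda_m$. Both are therefore $\cO_C$-modules, and they decompose over the points $y$.

If $y\notin R_\infty$, the factor of $\bP$ at $y$ has unit leading coefficient, so $\Lambda_0=\Lambda_m$ on this summand. It follows that the intermediate lattices decompose too. In the eigenspaces $\Lambda^\pm$ of $\theta_1$ we have
\begin{equation}\label{matrix}
\theta_2=\begin{pmatrix}w&b\\ c&-w\end{pmatrix},\qquad bc=1-w^2 .
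\end{equation}
The summand is thus given by $\Lambda=\Lambda^+$ and a lattice $b\Lambda^-$ between $(1-w^2)\Lambda$ and $\Lambda$.

If $y\in R_\infty$, all four blocks are isomorphisms by \eqref{blocks}. So $\Lambda=\Lambda_0^+$ determines $\Lambda_0$ and $\Lambda_m$. By \eqref{cross}, $\Lambda_m/\Lambda_0\cong\Lambda/(w+1)^{-1}\Lambda$.

At $\bar x\in\Sigma$, the two level structures agree exactly when $t\mid b$ in \eqref{matrix}. We then argue with $w'$, $b/t$ and $(1-w^2)/t$ in place of $w$, $b$ and $1-w^2$.
\end{proof}

\subsection{Smoothness and properness}
For the rest of this section, $d_m$ is larger than a constant depending only on $n$, $g$ and $N$.

\begin{proposition}\label{smooth}
The fiber product defining $M$ is transverse, and $M$ is smooth of dimension $\dim A+p$. The map $f$ is proper with projective fibers.
\end{proposition}

\begin{proof}
The stack of all chains $\cV_0\subset\dots\subset\cV_m$ is smooth. We show that it is transverse to $\Bun_1\times\Bun_2$ over $\Bun\times\Bun$. Let $(\psi_0,\psi_m)$ be a cotangent vector killing both tangent spaces, where $\psi_j:\cV_j\to\cV_j\otimes\omega_X(\Sigma)$.

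Regluing the whole chain at a point outside $D\cup\Sigma$ shows that $\psi_m=-\psi_0$ generically. Call this map $\psi$. It anticommutes with $\theta_1$ and $\theta_2$, so it lies in $Lz$. It is therefore zero or generically invertible. The deformations of $\cV_m$ alone form $\Ext^1(\cV_m/\cV_{m-1},\cV_m)$. By Serre duality $\psi$ maps $\cV_m$ into $\cV_{m-1}\otimes\omega_X(\Sigma)$. So $\det\psi$ vanishes on $D_m$, and $\psi=0$ once $d_m>2n(2g-2+N)$. After rigidification the dimension is $2nd-n^2N+1=\dim A+p$.

The bundle $\cE_1$ is a torsion-free sheaf of rank one on $C'\times_XY_1$. Suppose $Y_1$ is geometrically connected. Then this curve is integral, and its compactified Picard space is proper over $A^\heartsuit$, with projective fibers, in each degree \cite{AK}. Given $\cE_1$, the operator $\theta_2$ is determined by $\det\varphi\cdot z$. This is a twisted endomorphism of $\cE_1$, linear over $C'$ and antilinear over $Y_1$, with prescribed square. No nonzero map of this kind has square zero. So the solutions have no points at infinity, and they form a finite scheme over the compactified Picard space.

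If $Y_1$ splits, use the eigenbundle $\cV_0^+$ on $C'$ instead. The map $\det\varphi\cdot z$ places $\cV_0^-$ between two fixed twists of $\cV_0^+$, hence in a relative Quot scheme.

In both cases the $\cV_j/\cV_0$ form a flag in $\cV_0(D)/\cV_0$, and the remaining conditions are closed.
\end{proof}

\subsection{Dimension estimates}
Here we work over an uncountable algebraically closed field $\Omega$. The first lemma is proved by the method of Ellingsrud and Str\o mme \cite{ES}.

\begin{lemma}\label{hilb}
The chains of ideals $I_0\supset\dots\supset I_{j-1}\supset\xi I_0$ in $\Omega[[t,\xi]]$ with given finite colengths, where $I_0$ has colength $c$, form a variety of dimension at most $c$. If $j=1$ and $c>0$, the dimension is at most $c-1$, and the non-curvilinear ideals form a subvariety of dimension at most $c-2$.
\end{lemma}

\begin{proof}
Put $\xi=y^j$. A chain is the same as the ideal $\bigoplus_{i=0}^{j-1}y^iI_{j-1-i}$, which is a point of the smooth $\mu_j$-fixed locus in the Hilbert scheme of the $(t,y)$-plane. Let $\mathbb G_m$ act with weights $\mathrm{wt}(t)\gg\mathrm{wt}(y)>0$. Our variety is projective and invariant. By the Bia\l ynicki-Birula decomposition, its dimension is at most the largest number of negative tangent weights at one of its monomial ideals.

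Consider a box of the Young diagram with $l$ boxes beyond it in the $t$-direction and $a$ in the $y$-direction. It contributes the weights $t^{l+1}y^{-a}$ and $t^{-l}y^{a+1}$. It gives a negative $\mu_j$-invariant weight exactly when $l>0$ and $a\equiv-1\pmod j$. In each column, the number of boxes with $a\equiv-1$ equals the number whose $y$-exponent is $\equiv-1$. In total there are $c$ of these.

For $j=1$ we lose one box in each row. There is a single row only for $(t^c,y)$, and an ideal degenerating to this one is curvilinear.
\end{proof}

\begin{lemma}\label{fibers}
For $a\in A^\heartsuit(\Omega)$ one has $\dim M_a\le p+\rho-\rho'$. If $\rho=0$ and $C$ is smooth along $R\cup R_\infty$, the connected components of $M_a$ are irreducible.
\end{lemma}

\begin{proof}
First let $\rho=0$. We adapt the argument of \cite{AIK}. Compare $M_a$ with the space of rank one torsion-free sheaves on $C$ carrying the data (1) and (2) of Lemma \ref{spectral}. Both are obtained from a base point by changing the local data at finitely many fixed points and tensoring with a line bundle on $C$. The same identifications, coming from $L^\times$, are made in both. Corresponding subsets therefore have the same dimension.

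Take $c\ge p$. A sheaf of degree $-c$ embeds in $\cO_C$ in a projective space of ways, of dimension at least $c-p$. By Lemma \ref{hilb}, the ideals of colength $c$ in $\cO_C$, with the extra data, form a family of dimension at most $c$. Indeed, a point of $R\cup R_\infty$ contributes at most its colength. Any other point in the support contributes at most its colength minus one, plus one if it moves. Hence $\dim M_a\le p$. This bound holds for all values of the $d_j$.

The same count shows that the sheaves which fail to be invertible at a point outside $R\cup R_\infty$ form a subset of dimension less than $p$. By Proposition \ref{smooth}, every component of $M_a$ has dimension $p$. Suppose $C$ is smooth along $R\cup R_\infty$. Then the invertible sheaves are dense, and those with given degree and given $E$ form one $\Pic^0(C)$-orbit. This proves the second assertion.

Now let $\bar x$ lie below a vertical component. The lattices
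\[
\Lambda_0^\pm\to\Lambda_1\to\dots\to\Lambda_{m-1}\to\Lambda_m^\pm
\]
form a representation $\Lambda$ of an affine quiver, of type $\widetilde D_{m+2}$, or $\widetilde A_3$ if $m=1$. Its rank is $n\alpha$, where $\alpha$ is the minimal imaginary root. For a finite-dimensional representation $U$, the Euler form gives the defect
\[
\partial U=\langle U,\alpha\rangle=\dim U_m^++\dim U_m^--\dim U_0^+-\dim U_0^- .
\]
We use the following standard facts \cite{Ri}. An indecomposable is preprojective, regular or preinjective according as $\partial>0$, $\partial=0$ or $\partial<0$. Preprojectives are closed under extensions. If $Q$ is preprojective and $U$ is regular or preinjective, then $\Hom(U,Q)=\Ext^1(Q,U)=0$. The indecomposable preprojectives $Q_1,Q_2,\dots$ have only scalar endomorphisms. They can be ordered so that $\Hom(Q_i,Q_j)=0$ for $i>j$ and $\Ext^1(Q_i,Q_j)=0$ for $i\le j$.

If $\Lambda/t\Lambda$ is regular, then $t\nmid\bP$. Otherwise \eqref{pencil} gives, for every $\lambda\ne0,\pm1$, a nonzero vector killed by $\theta_2\varphi-\lambda\varphi\theta_1$ modulo $t$. This vector defines a nonzero map to $\Lambda/t\Lambda$ from the simple regular representation of dimension $\alpha$ with parameter $\lambda+\lambda^{-1}$. But a regular representation meets only finitely many tubes.

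Passing to a subrepresentation of $\Lambda$ with finite quotient $U$ divides $\bP$ by $t^{\partial U}$. As long as $\Lambda/t\Lambda$ is not regular, it has a preprojective quotient, and we pass to the kernel. Since $\bP$ stays integral, this process stops at some $\Lambda^\circ$ with regular reduction. The quotient $\Lambda/\Lambda^\circ$ is preprojective, and its defect is the multiplicity of the fiber in $C$.

Filter $\Lambda/\Lambda^\circ$ by $t$-stable subrepresentations with successive quotients $Q_{i_1},Q_{i_2},\dots$, where $i_1\ge i_2\ge\cdots$. This is possible because the sum of the isotypic parts of index at least $i$ is preserved by every endomorphism. Let $\Lambda'\subset\Lambda''$ be a step with quotient $Q_i$. It is determined by an embedding $Q_i\to\Lambda'/t\Lambda'$, up to scalars.

If $Q_j$ is a summand of $\Lambda'/t\Lambda'$, the map $\Lambda'\to Q_j$ kills $\Lambda^\circ$. It is therefore nonzero on an earlier quotient, and $j\ge i$. So $\Ext^1(Q_i,\Lambda'/t\Lambda')=0$, and the step depends on at most $n\,\partial Q_i-1$ parameters.

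Do this at all $\rho'$ vertical fibers. The chain given by the $\Lambda^\circ$ has spectral curve $C_0$, so it depends on at most $p-(n-1)\rho$ parameters. The steps add at most $n\rho-\rho'$.
\end{proof}

\begin{lemma}\label{severi}
Let $Z\subset A^\heartsuit$ be irreducible and closed. Take $\rho,\rho',\delta$ at its generic point, and let $\sigma$ be the number of singular points of $C_0$ on $R\cup R_\infty$. Then
\[
\dim Z\le\dim A-(n+1)\rho+\rho'-\delta-\sigma .
\]
\end{lemma}

\begin{proof}
Let $\cO_y\subset\widetilde\cO_y$ be the local ring of $C_0$ at a singular point $y$ and its normalization. Let $h_y$ be the product of a generator of the conductor and a general linear form. The ideals $h_yu\,\cO_y$, for $u\in\widetilde\cO_y^\times/\cO_y^\times$, form a family of dimension $\delta_y$. They are not curvilinear, and their colength is $c_y=2\delta_y+\mathrm{mult}_y\le4\delta_y$.

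Put $c=\sum c_y$. Consider the subschemes $W\subset\mathbb S$ made of non-curvilinear punctual pieces of lengths $c_y$, with $\sigma$ of the pieces supported on $R\cup R_\infty$. By Lemma \ref{hilb} they form a family of dimension at most $c-\sigma$. The generic $C_0$ contains a $\delta$-dimensional family of them.

By \eqref{numerics} and the definition of $A^\heartsuit$,
\[
c\le d-4n\rho<2(d-\rho)-nN-2n(g-1)=C_0^2-(2p_a(C_0)-2).
\]
So $H^1(C_0,I_W(C_0))=0$ for every integral curve of this class containing $W$. The tangent space to the family of such curves has dimension $C_0^2+1-p_a(C_0)-c=\dim A-(n+1)\rho-c$. Counting pairs $(C_0,W)$ in two ways shows that $C_0$ depends on at most $\dim A-(n+1)\rho-\delta-\sigma$ parameters. The vertical fibers add $\rho'$, and $C$ determines $a$ up to finitely many choices.
\end{proof}

\subsection{The support theorem}
\begin{theorem}\label{support}
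Let $\cL$ be a rank one $\Ql$-local system on $M$ of order at most two, pulled back along the map recording $E$. Every geometric simple summand of $Rf_*\cL$ has support $A^\heartsuit$.
\end{theorem}

\begin{proof}
The decomposition theorem applies by Proposition \ref{smooth}. Let $i:Z\to A^\heartsuit$ be a support, with geometric generic point $a$. We first prove Ng\^o's inequality \cite[\S7]{Ngo}, in a form that does not require equidimensional fibers:
\begin{equation}\label{ngo}
\dim M-\dim Z+\tilde p\le2\dim M_a .
\end{equation}

Let $W\subset H^*(M_a,\cL)$ be the image of $i^!Rf_*\cL\to i^*Rf_*\cL$ on stalks at $a$. This map is zero on the summands with larger support, so $W$ is the contribution of the summands with support $Z$. By Verdier duality, $W$ is symmetric about the degree $\dim M-\dim Z$.

Cup product with a class in $H^*(M_a)$ extends to an endomorphism of $Rf_*\cL$, with a shift, over the strict henselization at $a$. So does the cap product $\iota_\lambda$ with $\lambda\in H_1(\Pic^0(C'_a))$, because $\Pic^0(C')$ is smooth over the base \cite[\S7.4]{Ngo}. All these operators therefore preserve $W$. The $\iota_\lambda$ are antiderivations.

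Choose a nonzero $\beta\in W$ of lowest degree, supported on one connected component of $M_a$. Let $\omega$ be an ample class on that component. The stabilizers in $\Pic^0(C'_a)$ are affine, as one sees by pulling back to the normalization. So a closed orbit is an abelian variety of dimension $\tilde p$. Restricting $\omega$ to this orbit shows that the form $\iota_{\lambda'}\iota_\lambda\omega\in H^0$ has rank $2\tilde p$. Hence there are $\lambda_j$ and $\alpha_j\in H^1$, for $1\le j\le2\tilde p$, with $\iota_{\lambda_j}\alpha_{j'}=\delta_{jj'}$.

Each $\iota_{\lambda_j}$ kills $\beta$. Applying all of them to $\alpha_1\cdots\alpha_{2\tilde p}\beta$ gives $\pm\beta$, so this element of $W$ is nonzero. By symmetry, $W$ is nonzero in some degree at least $\dim M-\dim Z+\tilde p$. This proves \eqref{ngo}.

By Lemma \ref{severi} the left side of \eqref{ngo} is at least $2p+2\rho-\rho'+\sigma$. By Lemma \ref{fibers} the right side is at most $2p+2\rho-2\rho'$. Hence $\rho'=\sigma=0$, and $W$ is nonzero in degree $2p$.

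Now $f$ is flat along $M_a$, the connected components of $M_a$ are irreducible, and $\cL$ is trivial on each of them. Over the strict henselization, the trace maps of the connected components send $R^{2p}f_*\cL$ to a constant sheaf, isomorphically on the closed stalk. So $R^{2p}f_*\cL$ has no nonzero section supported at the closed point unless this point is generic. Therefore $Z=A^\heartsuit$.
\end{proof}

\subsection{Simple points}
We say that $a$ is \emph{simple} at a place $x$ if two conditions hold. First, over $x$ the curve $C$ is regular and has no vertical component. Second, $C\cap(R\cup R_\infty)$ has length at most one over each geometric point of $x$, and is empty there if $x\in\Sigma$.

Let $\Delta(\bP)$ be the product of the leading coefficient of $\bP$, its discriminant, and its resultant with $T^2-\theta_3^2$. Since $q$ is odd, $\Delta$ is a squarefree polynomial in the coefficients. If $x\notin\Sigma$ and $\Delta(\bP)$ has at most a simple zero at $x$, then $a$ is simple at $x$. A double zero at a given point is a condition of codimension two on $1$-jets. So the everywhere simple points contain a dense open subset of $A$.

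A \emph{local datum} at $x$ consists of multiplicities $d_{1,x},\dots,d_{m,x}$, all zero if $x\in\Sigma$, and a regular $P_x\in F_x[T]$ satisfying the integrality conditions of Section \ref{invariants}.

\begin{lemma}\label{global}
Given a local datum at $x$, there are points $a\in A^\heartsuit(k)$, with $d_m$ arbitrarily large, such that $D_j$ has multiplicity $d_{j,x}$ at $x$, $P$ is as close to $P_x$ as we like, and $a$ is simple at all other places.
\end{lemma}

\begin{proof}
We use Poonen's device of varying a function by powers with zero derivative \cite{Po}. Fix a rational generator $\theta_3$ and a regular monic $Q\in F[T]$ of degree $n$. Let $S_0$ be a finite set of places containing $x$, $\Sigma$ and at least one other place. Enlarge it so that outside $S_0$ the element $\theta_3$ is a generator, $Q$ is integral, $\Delta(Q)$ is a unit, and the residue fields have more than $\deg\Delta$ elements. Choose two further places $\infty$ and $y_1$, with $y_1$ of large degree.

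By strong approximation there is $\bP_0\in F[T]$ of degree $n$, integral outside $S_0\cup\{\infty\}$, with the following properties.
\begin{itemize}
\item At $x$ it is close to $P_x$.
\item At the other places of $S_0$ it is close to a monic polynomial for which $w$, in a local generator, satisfies an Eisenstein equation. At places of $\Sigma$ we ask this of $w'-1$ instead.
\item The polynomial $\Psi(h)=\Delta(\bP_0+hQ)$ and its coefficientwise differential $d\Psi(h)$ have no common root modulo $y_1$.
\end{itemize}
For the last property, choose $\bP_0$ modulo $y_1$ so that the line $\bP_0+hQ$ avoids the singular locus of $\{\Delta=0\}$, and then choose a general first derivative.

The leading coefficient of $\Psi$ is $\Delta(Q)$. So outside $S_0\cup\{\infty\}$, the common roots of $\Psi$ and $d\Psi$ lie over a finite set $S_1$. Take $h=h_0^q$, where $h_0$ is regular away from $\infty$, has a pole of large order at $\infty$, is very small at $S_0$, and makes $\Psi(h)$ a unit at $S_1$. Since $dh=0$, the function $\Psi(h)$ has only simple zeros outside $S_0\cup\{\infty\}$.

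Let $P$ be the monic multiple of $\bP_0+hQ$, and put into $D_m$ the zeros of the leading coefficient. At $\infty$ we have $P\equiv Q$. Thus $a$ is simple away from $x$. An Eisenstein place makes $P$ irreducible over every \'etale cover. Finally $\delta$ and $\rho$ are bounded in terms of the local datum, while $d_m$ is arbitrarily large.
\end{proof}

\section{Towards the intersection number}

The invariant $P$ is fixed by Frobenius on $\cZ(\bD)$. It is therefore locally constant, with values in $F[T]$. Let $\cZ(\bD,P)$ be the corresponding open and closed part, and $\mathbb I^\mu(\bD,P)$ its degree. The coefficients of $P$ have bounded poles, so only finitely many $P$ occur.

In this section and in Section \ref{orbital} we divide by $\cN^{\mathbb Z}$ instead of $\Pic_X(k)$. This multiplies all degrees and all point counts by the same constant.

\subsection{The local spaces}
Fix a local datum at $x\notin S$. Put $\breve F_x=F_x\widehat\otimes_k\bar k$ and $\breve L_x=L_x\otimes\breve F_x$. Let $\breve V$ be the $B\otimes\breve F_x$-module of rank two over $\breve L_x$. A \emph{Frobenius structure} is a $\tau$-linear automorphism $\Phi$ of $\breve V$ commuting with $B$. These form a torsor under $\breve L_x^\times$. By Lang's theorem, their isomorphism classes form a torsor under the free abelian group on the factors of $L_x$. Each has automorphism group $L_x^\times$.

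For a word $\mu$ of length $r$, let $\cZ_x^\mu(\Phi)$ be the classical ind-scheme classifying the following data:
\begin{itemize}
\item $r$ legs in the formal neighborhood of $x$;
\item for $0\le i\le r$, a chain of lattices $\Lambda^{(i)}_0\subset\dots\subset\Lambda^{(i)}_m$ in $\breve V$, with determinant divisors $d_{j,x}x$, whose first term is $\theta_1$-stable and whose last term is $\theta_2$-stable.
\end{itemize}
If $x\in\Sigma$, the two induced level structures must agree. Successive chains must differ by a modification of type $\mu_i$ at the $i$-th leg, and $\Lambda^{(r)}=\Phi(\Lambda^{(0)})(D_\infty)$. Let $\cZ_x^\mu$ be the disjoint union over the classes of $\Phi$. Let $T_x$ be the sum of the classes \eqref{tangent} over the legs.

\begin{lemma}\label{local}
\begin{enumerate}
\item An open subgroup of $L_x^\times$ acts trivially on $\cZ^\mu_x$, and the $L_x^\times$-translates of one projective subscheme contain all its points.
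\item If $P_x$ is replaced by a sufficiently close polynomial, the space $\cZ^\mu_x$, its group action, and the class $T_x$ on its reduced locus do not change.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The argument goes back to \cite{KL}. All the lattices are stable under $t^c\theta_1$ and $t^c\theta_2$, where $c=1+\sum d_{j,x}$. They are therefore stable under an order $\mathfrak B\subset B$, and $\mathfrak B^\times\cap L_x^\times$ acts trivially.

Over $\bar k$, this order contains a fixed multiple of a maximal order, and the lattices stable under a maximal order form one $\breve L_x^\times$-orbit. So $\Lambda_0^{(0)}$ is within bounded distance of the translate of a fixed lattice by some $l\in\mathcal D=\breve L_x^\times/\cO_{\breve L_x}^\times$. Write $\Phi=b\Phi_0$. The Frobenius condition confines $b+\tau l-l$ to a finite subset of $\mathcal D$. This leaves finitely many classes $\Phi$, and for each of them finitely many $l$ modulo $\mathcal D^\tau=L_x^\times/\cO_{L_x}^\times$.

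(2) A nearby polynomial is the characteristic polynomial of some $w_1\in L_x$ close to $w$. Write $w_1^2-\theta_3^2=u^2(w^2-\theta_3^2)$ with $u$ close to $1$. Then $\theta_2'=\theta_1^{-1}(w_1+uz)$ has the same square as $\theta_2$, and $(\theta_1,\theta_2')$ has the new invariant. The element $(1+\theta_2'\theta_2^{-1})/2\in B^\times$ conjugates $\theta_2$ to $\theta_2'$. It is close to $1$, and the same order $\mathfrak B$ serves for both pairs. So it preserves every lattice in either moduli problem.
\end{proof}

We give $\cO_{L_x}^\times$ volume one. The \emph{mass} of a discrete $L_x^\times$-set is the sum over its orbits of the inverse volumes of the stabilizers.

\begin{lemma}\label{simple}
Suppose the local datum is simple. Then $\cZ_x^\mu$ is discrete and reduced. If $C$ misses $R$ over $x$, its mass is $1$ for $r=0$ and $0$ for $r>0$. If $C$ meets $R$ over $x$, its mass is $(\deg x)^r\,(1+(-1)^r\chi_1(x))$.
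\end{lemma}

\begin{proof}
By Lemma \ref{spectral}, the chains with given $E$ form one $\breve L_x^\times$-orbit, with stabilizer $\cO_{\breve L_x}^\times$. A modification changes one eigenlattice of $\Lambda_0$ and one of $\Lambda_m$, so it changes $E$. In the first case $E=0$, and there can be no legs.

In the second case $x$ splits in $Y_3$. At each geometric point of $x$ there are two values of $E$, according to whether $\det b$ or $\det c$ in \eqref{matrix} has the simple zero. An upper modification is given by a leg and a line in the kernel of $b$ or $c$ at that leg. There is exactly one, scheme-theoretically, and it exchanges the two values of $E$. The same holds for lower modifications by duality. The tangent space of $\cZ_x^\mu$ is that of the fiber of $p_r$, so it is zero.

There are $(\deg x)^r$ positions for the legs. The map $\Phi^{\deg x}$ exchanges the two values of $E$ exactly when $\chi_1(x)=-1$. So each position admits $1+(-1)^r\chi_1(x)$ consistent choices of $E$.

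In both cases, a consistent choice and an initial chain determine $\Phi$ up to $\cO^\times_{\breve L_x}$. By Lang's theorem each such choice contributes mass one.
\end{proof}

\subsection{Uniformization}
Let $P\in F[T]$ be regular and irreducible. Let $\cZ_S$ be the set of $K_S$-orbits of bases of the $B\otimes F_S$-module $V_S$ in which each $\theta_i$ is $K_S$-conjugate to $g_i^{-1}\theta g_i$. As in Lemma \ref{local}, it has finitely many $L_S^\times$-orbits. Let $O_S(P)$ be its mass.

When $S=\varnothing$ we also allow $\Fr$ to be replaced by $u\otimes\Fr$, for a line bundle $u$ on $C'$ defined over $k$. The degree condition becomes
\begin{equation}\label{degreeu}
\textstyle\sum\mu_i=2n\deg D_\infty+2\deg u .
\end{equation}

\begin{proposition}\label{unif}
Under this condition, the classical stack underlying $\cZ(\bD,P)$ is proper. It is isomorphic to
\[
\coprod\Big[(L^\times\times\cN^{\mathbb Z})\Big\backslash\Big(\cZ_S\times{\prod_{x\notin S}}'\cZ_x^{\mu_x}\Big)\Big].
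\]
The union is over the maps $\{1,\dots,r\}\to|X-S|$, and $\mu_x$ is the subword of $\mu$ indexed by the fiber over $x$.
\end{proposition}

\begin{proof}
This is a form of Rapoport--Zink uniformization; compare \cite{AH}. The generic fiber of a geometric point is the $B$-module $V$ with a global Frobenius structure. These structures form a torsor under $(L\otimes\bar k)^\times$. Apply Lang's theorem to the constants and to the Jacobian of $L$, as in Drinfeld's classification \cite{Dr}. It shows that their classes form a torsor under the kernel of the sum map $\bigoplus\mathbb Z\to\mathbb Z$, where the direct sum is over the places of $L$. Each has automorphism group $L^\times$. Nothing changes over a larger algebraically closed field.

Thus a global class is determined by its local classes. Multiplying $\Phi$ by $b$ multiplies $\det\Phi$ by $\mathrm{Nm}(b)^2$. So for any family of local classes, standard almost everywhere, the total valuation of the determinants is even. It is zero exactly when the family is global.

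At $S$, a level structure exists for exactly one class, the one spanned by its fixed vectors. Represent $u$ by an id\`ele $(u_x)$. At $x\notin S$ the lattices then give a point of $\cZ_x^{\mu_x}(u_x\Phi)$. For any family of nonempty local spaces, \eqref{degreeu} says that the total valuation is zero. Hence gluing lattices into $V$ defines a map from the displayed quotient to $\cZ(\bD,P)$, and this map is an equivalence on geometric points.

The map is formally \'etale. Indeed, the Frobenius of a square-zero extension factors through the quotient ring. So in any deformation the last chain is prescribed. What remains is to deform the legs and the successive modifications of this chain, and that problem is the same on both sides.

Almost all places are simple and carry no legs. By Lemma \ref{local} and the finiteness of the class number, the source has a proper closed substack containing all its points. This substack maps to the target by a surjective closed immersion. Formal \'etaleness extends the inverse from the reduced target to the whole target.
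\end{proof}

\subsection{The product formula}
For every local datum and every word $\mu$, there is a discrete cocompact subgroup $\Gamma\subset L_x^\times$ such that $\Gamma\backslash\cZ_x^\mu$ is a projective scheme. To see this, globalize the datum by Lemmas \ref{global} and \ref{local}(2). At the other places choose words making the discrete local spaces nonempty. The parity statement in the last proof allows us to choose $u$ satisfying \eqref{degreeu}. Then Proposition \ref{unif} shows that some $\Gamma\backslash\cZ_x^\mu$ is finite \'etale over a Frobenius fixed locus. That locus is projective over the projective fiber $M_a$.

For a projective scheme $Z$ embedded in a smooth variety $Z'$, Fulton's class $c_F(Z)=c(T_{Z'})\cap s(Z,Z')$ is independent of $Z'$. It is compatible with products and with finite \'etale covers. Siebert's formula \cite[Theorem 4.6]{Si} says that a perfect obstruction theory of rank zero on $Z$ has virtual class $\{c(T^{\rm vir})^{-1}\cap c_F(Z)\}_0$. Its proof is a computation with Segre classes, valid in every characteristic. We define
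\[
I_x(\mu)=\frac{\deg\{c(T_x)^{-1}\cap c_F(\Gamma\backslash\cZ_x^\mu)\}_0}{\vol(\Gamma\backslash L_x^\times)} .
\]
Modulo an open subgroup acting trivially, any two choices of $\Gamma$ are commensurable. So $I_x(\mu)$ does not depend on $\Gamma$. It is locally constant in $P_x$ by Lemma \ref{local}. For a simple datum it is the mass in Lemma \ref{simple}.

We multiply functions on words by the shuffle product
\[
(I\cdot I')(\mu)=\sum_{U\subset\{1,\dots,r\}}I(\mu_U)\,I'(\mu_{U^c}).
\]
They form a commutative integral domain. Indeed, terms of lowest length multiply in the shuffle algebra, which is a polynomial ring \cite{Ra}. The unit is supported on the empty word.

\begin{proposition}\label{product}
Put $c_L=\vol(L^\times\cN^{\mathbb Z}\backslash\mathbb A_L^\times)$. In the situation of Proposition \ref{unif},
\[
\mathbb I^\mu(\bD,P)=c_L\,O_S(P)\,\Big(\prod_{x\notin S}I_x\Big)(\mu).
\]
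\end{proposition}

\begin{proof}
Fix the places of the legs, and let $S'$ be a large finite set of places outside $S$. By Proposition \ref{unif}, this part of $\cZ(\bD,P)$ is a finite union of quotients of $\prod_{x\in S'}\cZ_x^{\mu_x}$ by discrete cocompact subgroups of $\prod_{x\in S'}L_x^\times$. Their covolumes add up to $c_LO_S(P)$.

Each quotient has a finite \'etale cover in common with $\prod_{x\in S'}\Gamma_x\backslash\cZ_x^{\mu_x}$. On this cover the virtual tangent bundle is $\sum T_x$, by \eqref{tangent}. Siebert's formula shows that the degree of the quotient is its covolume times $\prod I_x(\mu_x)$. Now sum over the places of the legs.
\end{proof}

\subsection{The intersection number as a trace}
Fix a point of $A^\heartsuit(k)$. The degree one Picard scheme of $C'$ is smooth over the base, and has a rational point over the given one by Lang's theorem. So there is a connected \'etale neighborhood $A'$ of our point, with a $k$-point above it, over which this scheme has a section $u$.

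The derived fiber product of the Hecke stacks defines a self-correspondence of $M$ over $A'$. It is proper over $M$ and has virtual dimension $\dim M$. Let $\zeta_\mu$ be the sum of the composites of its virtual class with the translations by $u^{-j}$, for $0\le j<n$. It induces an endomorphism of $Rf_*\Ql$ over $A'$.

\begin{proposition}\label{trace}
For every word $\mu$, every finite extension $k'/k$ and every $a\in A'(k')$,
\[
\Tr(\zeta_\mu\circ\mathrm{Frob}_a,\,H^*(M_{\bar a}))=(\#k'-1)\,c_L\Big(\prod_xI_x\Big)(\mu),
\]
where the right side is formed on $X_{k'}$.
\end{proposition}

\begin{proof}
Since $M$ is smooth and $f$ is proper, the trace is the degree of the part over $a$ of the intersection of $\zeta_\mu$ with the graph of Frobenius \cite[Proposition A.12]{YZ1}. The Frobenius over $k'$ is again of the kind considered in Section 2, with $D_\infty$ replaced by a sum of its translates.

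The fixed points satisfy $\cV^{(r)}\cong u^j\otimes\cN^i\otimes\Fr\cV^{(0)}$ for some $i\in\mathbb Z$. If $\sum\mu_i-2n\deg D_\infty$ is even, the degrees allow exactly one pair $(i,j)$, and Proposition \ref{product} applies. The factor $\#k'-1$ comes from the rigidification. If this number is odd, there are no fixed points, and the right side vanishes by the parity statement in the proof of Proposition \ref{unif}.
\end{proof}

\section{The analytic side}

\subsection{The orbital integrals}\label{orbital}
Apply the preceding constructions to the pair $(Y_0,Y_3)$, whose third cover is again $Y_3$. Over $\Sigma$ and $S$ choose the first sheet of $Y_0$, and the images in $Y_3$ of the points already chosen. This orientation is $\tau$-stable, and we take $D_\infty=0$. The base $A$ and the set $\cZ_S$ are the same as before. Write $f':M'\to A^\heartsuit$ for the new fibration.

Here $\cV_0=\cV^+\oplus\cV^-$ and $\cV_m=\nu_{3*}\cE_3$. The divisor $E$ is a pair $(E^+,E^-)$ of divisors on $Y_3$. They come from the determinants of the maps $\nu_3^*\cV^\pm\to\cE_3$, with the forced zeros over $\Sigma$ removed from $E^-$.

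We use only the empty word, for which the local spaces are discrete. Let $J_x(s)$ be the mass of the local space at $x$, with each point weighted by
\begin{equation}\label{weight}
\eta(E^+)\,q^{s(\deg E^--\deg E^+)} .
\end{equation}
For $x\notin\Sigma$ this is the orbital integral of \cite{HL}, in the lattice form of \cite[\S2.4]{LM}, with $s$ rescaled. The proof of Lemma \ref{local}(2) shows that it is locally constant in $P_x$. By Proposition \ref{unif}, the global count with invariant $P$, weighted away from $S$, is
\begin{equation}\label{Jglobal}
\mathbb J(\bD,P,s)=c_L\,O_S(P)\prod_{x\notin S}J_x(s).
\end{equation}

We regard $J_x$ as the function on words whose value on any word of length $r$ is $(\log q)^{-r}J_x^{(r)}(0)$. By the Leibniz rule, products of functions of $s$ become shuffle products.

\begin{lemma}\label{simplematch}
For a simple local datum, $I_x=J_x\ne0$.
\end{lemma}

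\begin{proof}
Apply Lemma \ref{simple} to $(Y_0,Y_3)$. If $C$ misses $R$ over $x$, then $J_x(s)=1$. Otherwise there are two orbits of mass one. On the first, $E^-$ is a point over $x$ and $E^+=0$, and on the second the roles are reversed. So $J_x(s)=q_x^s+\chi_1(x)q_x^{-s}$. Its derivatives are the masses of Lemma \ref{simple} for $(Y_1,Y_2)$.
\end{proof}

Let $\cL_\eta$ be the local system on $M'$ with trace function $\eta(E^+)$. Let $M'^{\,j}$ be the open and closed part where $\deg E^--\deg E^+=j$. For $a\in A'(k')$, the Grothendieck--Lefschetz formula gives
\begin{equation}\label{Jtrace}
\sum_jj^r\,\Tr(\mathrm{Frob}_a,\,H^*(M'^{\,j}_{\bar a},\cL_\eta))=(\#k'-1)\,c_L\Big(\prod_xJ_x\Big)(\mu).
\end{equation}

\subsection{The period integrals}\label{periods}
We now divide by $\Pic_X(k)$ again. Let $Z_0$ and $Z_3$ be the two cycles for $(Y_0,Y_3)$ and the empty word. They are groupoids over $G(F)\backslash G(\mathbb A)/K$. Extend their bundles across $S$ by the lattices $g_1^{-1}\cO_S^{2n}$ and $g_2^{-1}\cO_S^{2n}$, in bases where the involutions equal $g_i^{-1}\theta g_i$. The periods of the introduction are
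\[
\mathscr P_0(\phi,s)=\sum_{b\in Z_0}\frac{\phi(b)\,q^{2s(\deg\cV^+-\deg\cV^-)}}{\#\Aut b},\qquad
\mathscr P_3(\phi)=\sum_{b'\in Z_3}\frac{\phi(b')\,\eta(\det\cE_3)}{\#\Aut b'} .
\]
Thus the measures give volume one to the level subgroups. We normalize $\langle\phi,\phi\rangle$ in the same way. The sums are finite for cuspidal $\phi$.

Let $\mathbb K_h$ be the kernel function of $h\in\mathscr H$, and put
\[
\mathbb J(h,s)=q^{-(nN+e)s}\sum_{b,b'}\mathbb K_h(b,b')\,\frac{q^{2s(\deg\cV^+-\deg\cV^-)}\,\eta(\det\cE_3)}{\#\Aut b\cdot\#\Aut b'} .
\]

\begin{lemma}\label{expansion}
For an admissible datum, every invariant that occurs on either side is regular and irreducible, and $\mathbb J(h_\bD,s)=\sum_P\mathbb J(\bD,P,s)$. All the sums are finite.
\end{lemma}

\begin{proof}
At $S$ the map $\varphi$ is given by a matrix in $g_2K_Sg_1^{-1}$. So the first claim follows from \eqref{blocks}, \eqref{cross} and condition (1). If $n=1$ and $S=\varnothing$, it holds because $\theta_3^2$ is not a square in $F$.

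The number $\mathbb K_{h_\bD}(b,b')$ counts the chains from $b$ to $b'$ with divisors $\bD$. The determinant of $\nu_3^*\cV^\pm\to\cE_3$ has degree $\deg\cE_3-2\deg\cV^\pm$. Taking $E^\pm$ away from $S$ and using condition (2), we get
\[
2(\deg\cV^+-\deg\cV^-)=\deg E^--\deg E^++nN+e .
\]
The character $\eta$ is trivial on pull-backs from $X$ and at the points over $S$. So $\eta(\det\cE_3)=\eta(E^+)$. Each chain therefore has the weight \eqref{weight}. Finiteness follows from Proposition \ref{unif}.
\end{proof}

The next lemma is a standard isolation argument; compare \cite{CX}.

\begin{lemma}\label{projector}
Some $h_\pi\in\mathscr H$ acts on $L^2(G(F)\backslash G(\mathbb A)/K)$ as the orthogonal projector onto $\pi^K$.
\end{lemma}

\begin{proof}
We may assume $\pi^K\ne0$. At level $K$, the spectral decomposition \cite{MW} involves finitely many cuspidal data up to unramified twist. The twists of each are parametrized by a complex diagonalizable group. Its map to $\operatorname{Spec}\mathscr H$ is finite, as one sees from the Satake parameters at one place. So its image is closed.

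By Jacquet and Shalika \cite{JS}, the Hecke eigenvalues at almost all places determine the cuspidal datum. Hence the character of $\pi$ lies in none of these closed sets except its own. Take $h_\pi$ equal to $1$ at $\pi$ and $0$ on the others, and use multiplicity one.
\end{proof}

\section{Conclusions}

\subsection{Comparison of the two sides}
\begin{proposition}\label{onbase}
Let $d_m$ be large. For every $a\in A^\heartsuit(k)$ one has $\prod_xI_x=\prod_xJ_x$.
\end{proposition}

\begin{proof}
Fix a word $\mu$ and a neighborhood $A'$ of $a$ as in Proposition \ref{trace}. Decompose the perverse cohomology sheaves of $Rf_*\Ql$ into generalized eigenspaces of $\zeta_\mu$. By Theorem \ref{support}, the trace in Proposition \ref{trace} is a linear combination of trace functions of irreducible perverse sheaves with support $A'$. The same holds for the left side of \eqref{Jtrace}.

By Lemma \ref{simplematch}, the two combinations agree at the points of a dense open subset, over every finite extension of $k$. The irreducible sheaves are the middle extensions of irreducible local systems on a smaller open subset. By Chebotarev's theorem the trace functions of distinct ones are linearly independent. So the two combinations have the same coefficients, and they agree at $a$.
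\end{proof}

\begin{proposition}\label{afl}
For every local datum one has $I_x=J_x$.
\end{proposition}

\begin{proof}
Choose $a$ as in Lemma \ref{global}, so close to the datum that $I_x$ and $J_x$ are unchanged. By Proposition \ref{onbase} and Lemma \ref{simplematch},
\[
(I_x-J_x)\cdot\prod_{y\ne x}J_y=0 .
\]
Each $J_y$ is nonzero, almost all of them equal $1$, and the ring is an integral domain.
\end{proof}

\subsection{Proof of Theorems \ref{terms} and \ref{main}}
Let $P$ be regular and irreducible. If it violates an integrality condition, it occurs on neither side. Otherwise $\cZ(\bD,P)$ is proper by Proposition \ref{unif}. Propositions \ref{product} and \ref{afl}, together with \eqref{Jglobal}, give
\[
\mathbb I^\mu(\bD,P)=\der\mathbb J(\bD,P,s).
\]
This is Theorem \ref{terms}.

For an admissible datum, sum over $P$ using Lemma \ref{expansion}. We find that $\cZ(\bD)$ is proper and that
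\[
\mathbb I^\mu(\bD)=\der\mathbb J(h_\bD,s).
\]
In particular, the intersection numbers define a linear form on $\mathscr H$ which depends only on the action of $\mathscr H$ on automorphic forms. The projector $h_\pi$ has kernel $\sum_\phi\phi(b)\overline{\phi(b')}/\langle\phi,\phi\rangle$. Hence
\[
\mathbb J(h_\pi,s)=q^{-(nN+e)s}\sum_\phi\frac{\mathscr P_0(\phi,s)\mathscr P_3(\overline\phi)}{\langle\phi,\phi\rangle},
\]
and Theorem \ref{main} follows. \qed

\subsection{Proof of Theorem \ref{steinberg}}
Let $\theta_1=g_1^{-1}\theta g_1$, and let $\theta_2$ be any $K_v$-conjugate of $g_2^{-1}\theta g_2$. Both send $\Lambda_j$ into $\Lambda_{j-1}$. The map $\Lambda_j/\Lambda_{j+1}\to\Lambda_{j-1}/\Lambda_j$ induced by $\theta_1$ is bijective for odd $j$ and zero for even $j$. For $\theta_2$ the parities are reversed. Hence $w$ and $z$ map $\Lambda_j$ onto $\Lambda_{j-2}$.

The roots of $P$ therefore have valuation $-1/n$. So $P$ is irreducible and prime to $T^2-1$. It is separable because $\operatorname{char}k\nmid n$. By \eqref{blocks} and \eqref{cross}, condition (1) holds.

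Over $L$, the ratio of the two off-diagonal entries of $z$ is $\pm\varphi_{11}\varphi_{21}/\varphi_{12}\varphi_{22}$. So the ratio in condition (2) is $|\det z_{21}|/|\det z_{12}|$, computed in the eigenlattices of $\theta_1$ on $\Lambda_0$. Now $z\Lambda_0=\Lambda_{-2}$, and $\theta_1$ has both eigenvalues on $\Lambda_{-2}/\Lambda_0$. So both determinants have valuation $-1$. Thus the datum is admissible, with $e=0$.

It remains to compare the periods. View $\phi\in\pi^K$ as a function of the lattice chain at $v$. Since $\pi_v$ is an unramified twist of the Steinberg representation, the sum of $\phi$ over the $q_v+1$ choices of one lattice, the others being fixed, is zero. For the twist in question we also have $\pi(\Pi)\phi=\phi$.

The period $\mathscr P_0$ is obtained from $\mathscr P_0^\circ$ by keeping the even lattices and summing over all choices of odd lattices that are not $\theta$-stable. By the relation above, this is $(-1)^n$ times the sum over the $2^n$ choices that are $\theta$-stable.

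Suppose $\theta$ has the same sign on two adjacent quotients of such a chain. Then the $q_v+1$ choices of the lattice between them are conjugate under a compact subgroup of $H_0(F_v)$, so the corresponding period vanishes. Only the two alternating chains remain. One is $\Lambda_\bullet$, and it gives $\mathscr P_0^\circ(\phi,s)$. The other is $h^{-1}\Pi\Lambda_\bullet$, where $h=(h^+,1)$ and $|\det h^+|=q_v^{-1}$. It gives $q_v^{-2s}\mathscr P_0^\circ(\phi,s)$.

The same computation applies to $\mathscr P_3$, with $s=0$, because $\eta$ is trivial at $v$ and $g_2=g_1\Pi$. Therefore
\[
\mathscr P_0(\phi,s)=(-1)^n(1+q_v^{-2s})\,\mathscr P^\circ_0(\phi,s),\qquad
\mathscr P_3(\overline\phi)=2(-1)^n\,\mathscr P^\circ_3(\overline\phi),
\]
and the formula follows from Theorem \ref{main}. \qed

\begin{thebibliography}{GKZ}
\bibitem[AIK]{AIK} A.~Altman, A.~Iarrobino and S.~Kleiman, \emph{Irreducibility of the compactified Jacobian}, in Real and complex singularities (Oslo, 1976), 1--12.
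\bibitem[AK]{AK} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980).
\bibitem[AH]{AH} E.~Arasteh Rad and U.~Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. 7 (2014).
\bibitem[Bi]{Bi} P.~Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.
\bibitem[CX]{CX} L.~Cai and B.~Xu, \emph{Isolation of the cuspidal spectrum: the function field case}, Sci. China Math. 65 (2022).
\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Proof of the Petersson conjecture for $GL(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).
\bibitem[ES]{ES} G.~Ellingsrud and S.~A.~Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).
\bibitem[FJ]{FJ} S.~Friedberg and H.~Jacquet, \emph{Linear periods}, J. Reine Angew. Math. 443 (1993).
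\bibitem[GKZ]{GKZ} B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).
\bibitem[Guo]{Guo} J.~Guo, \emph{On a generalization of a result of Waldspurger}, Canad. J. Math. 48 (1996).
\bibitem[HL]{HL} B.~Howard and Q.~Li, \emph{Intersections in Lubin--Tate space and biquadratic fundamental lemmas}, arXiv:2010.07365.
\bibitem[HS]{HS} B.~Howard and A.~Shnidman, \emph{A Gross--Kohnen--Zagier formula for Heegner--Drinfeld cycles}, Adv. Math. 351 (2019).
\bibitem[HM]{HM} N.~Hultberg and A.~Mihatsch, \emph{A linear AFL for quaternion algebras}, arXiv:2308.02458.
\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).
\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).
\bibitem[Li]{Li} H.~Li, \emph{A Gross--Kohnen--Zagier type formula for moduli of shtukas with Iwahori level structures}, arXiv:1904.11479.
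\bibitem[QL]{QL} Q.~Li, \emph{A proof of the biquadratic linear AFL for $GL(4)$}, arXiv:2505.22625.
\bibitem[LM]{LM} Q.~Li and A.~Mihatsch, \emph{On the linear AFL: the non-basic case}, arXiv:2208.10144.
\bibitem[LW]{LW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Po]{Po} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem[Ra]{Ra} D.~Radford, \emph{A natural ring basis for the shuffle algebra and an application to group schemes}, J. Algebra 58 (1979).
\bibitem[Ri]{Ri} C.~M.~Ringel, \emph{Tame algebras and integral quadratic forms}, Lecture Notes in Math. 1099, Springer, 1984.
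\bibitem[Si]{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[WZ]{WZ} X.~G.~Wang and Z.~Zhang, \emph{Relative fundamental lemmas for spherical Hecke algebras and multiplicative Hitchin fibrations: the Jacquet--Rallis case}, arXiv:2408.15155.
\bibitem[Wa]{Wa} Z.~Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.
\bibitem[YZ1]{YZ1} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).
\bibitem[YZ2]{YZ2} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. 189 (2019).
\end{thebibliography}
\end{document}
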